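\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\topentr}{\mathrm{h}_{\mathrm{top}}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[C*-algebras of Minimal Homeomorphisms]{The Classifiable C*-algebras Associated to Minimal Homeomorphisms of Prescribed Entropy}
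\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which classifiable C*-algebras are crossed products by homeomorphisms of compact metric spaces. They are those which have a trace, have $\Z$ as a direct summand of $K_1$, and whose $K_0$ group is the direct sum of a torsion free subgroup containing the unit and a subgroup on which all traces vanish. Each of them comes from a minimal homeomorphism of any given topological entropy on a space of dimension at most two, and we decide when the space can be connected and when it can have dimension at most one. In particular, every minimal homeomorphism of a connected 1-dimensional space, an irrational rotation for instance, shares its crossed product with minimal homeomorphisms of connected 1-dimensional spaces of every entropy in $[0,\infty]$.
\end{abstract}

\maketitle

\section*{Introduction}

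By a {\em dynamical system} $(X,S)$ we mean a homeomorphism $S$ of a compact metric space $X$. We write $C^*(\Z,X,S)$ for its crossed product, $M(X,S)$ for its simplex of invariant Borel probability measures and $\topentr(S)$ for its topological entropy. The system is {\em minimal} when all orbits are dense; minimal systems will always be infinite. The {\em suspension flow} $(Y,T)$ of $(X,S)$ is translation in the second coordinate on
\[
   Y=\bigl(X\times[0,1]\bigr)\big/\bigl((x,1)\sim(S(x),0)\bigr).
\]
A C*-algebra is {\em classifiable} if it is unital, simple, separable and nuclear, satisfies the UCT, and absorbs the Jiang--Su algebra $\cZ$. Traces are normalized. An element $u$ of an abelian group is {\em indivisible} if it is not of the form $ky$ with $k\geq2$ an integer.

For minimal Cantor systems one knows both which crossed products occur and how they are related to entropy. Every noncyclic simple dimension group is realized \cite{HPS}, the crossed product corresponds to the strong orbit equivalence class \cite{GPS}, and each class contains systems of all entropies \cite{BH,Su}. Itz\'a-Ortiz \cite{I} carried part of this picture to connected spaces. He showed that minimal time-$t$ maps of suspensions over strongly orbit equivalent Cantor systems give the same Elliott invariant, provided their invariant measures are invariant under the flows \cite[Theorem~3.3]{I}. From this he obtained pairs of uniquely ergodic minimal homeomorphisms of connected 1-dimensional spaces with different entropies and the same Elliott invariant \cite[Example~3.6]{I}. Lin and Phillips \cite{LP} proved that the algebras in these pairs are isomorphic.

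The crossed product of a minimal system is now known to be classifiable when $X$ is finite dimensional \cite{TW}, and more generally when the mean dimension is zero \cite{EN}. This leaves the question of which invariants occur, raised by Deeley, Putnam and Strung \cite{DPS3}; compare \cite[Problem~XXXVII]{STW}. The closest results we know are theirs. They realize $K_0=K_1=\Z$ with any finite dimensional trace simplex \cite{DPS1}, and $K_j=\Z^d\oplus F_j$, for $d\geq1$ and finite groups $F_0,F_1$, with a unique trace whose range on $K_0$ is $\Z$ \cite{DPS2,DPS3}. To reach general countable groups they pass from crossed products to orbit-breaking subalgebras. Li \cite{Li} reaches all stably finite classifiable algebras, by means of twisted groupoids.

In this paper we answer the question, and we prescribe the entropy at the same time. We prove (Theorem~\ref{main}) that a classifiable C*-algebra $A$ is the crossed product of a dynamical system if and only if
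\begin{enumerate}
\item[(A)] $A$ has a trace,
\item[(B)] $K_1(A)$ has a direct summand isomorphic to $\Z$, and
\item[(C)] $K_0(A)=H\oplus G_0$, where $H$ is torsion free and contains $[1]$, and every trace vanishes on $G_0$.
\end{enumerate}
When these hold, the system can be chosen minimal, with $\dim X\leq2$ and with any entropy in $[0,\infty]$. One can have $\dim X\leq 1$ exactly when $K_0(A)$ is torsion free, and $X$ connected exactly when $[1]$ is indivisible. So the phenomenon found in \cite{I} for certain time-$t$ maps occurs for {\em every} minimal homeomorphism of a connected 1-dimensional space, for all entropies, and with no assumption on invariant measures (Corollary~\ref{curves}). The necessity of (A)--(C) is a short consequence of theorems of Connes and Exel, and almost all of the work goes into sufficiency.

There are five sections. Section~1 reads the invariant of a crossed product from the suspension flow and proves necessity. Section~2 is about presentations of nilpotent groups by positive words. In Section~3 these presentations are assembled into a minimal flow with prescribed cohomology, along the towers of a given Cantor system. Section~4 shows that the resulting system has the invariant measures and the entropy of the Cantor system. Section~5 contains the main theorem and examples.

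\section{$K$-groups and traces}

The $K$-theory of a crossed product by $\Z$ is that of the suspension with the degrees exchanged, and traces become average winding numbers. In this section we recall this and deduce (A)--(C). Cohomology is \v{C}ech cohomology with integer coefficients, so $H^1(Y)$ is the group of homotopy classes of maps $Y\to S^1$.

Let $(Y,T)$ be the suspension flow of $(X,S)$. Define $\theta\colon Y\to\R/\Z\cong S^1$ by $\theta([x,s])=s$. Given a map $z\colon Y\to S^1$, let $\rot_z(x)$ be the increment of $\frac1{2\pi}\arg z$ along the path $s\mapsto[x,s]$, $0\leq s\leq1$. For $\mu\in M(X,S)$ put
\[
   \langle\mu,[z]\rangle=\int_X\rot_z\,d\mu .
\]
This is Schwartzman's asymptotic cycle \cite{Sch}. It is well defined on $H^1(Y)$ because $\rot_z$ is additive in $z$ and is a coboundary when $z$ has a continuous logarithm. Let $\tau_\mu$ be the trace on $C^*(\Z,X,S)$ induced by $\mu$. If $S$ is minimal then $\mu\mapsto\tau_\mu$ is an affine homeomorphism onto the trace simplex.

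\begin{theorem}[Connes \cite{C}, Exel {\cite[Theorem~V.11]{E}}]\label{CE}
Let $A=C^*(\Z,X,S)$. There are isomorphisms $K^0(Y)\cong K_1(A)$ and $k\colon K^1(Y)\to K_0(A)$, natural for factor maps, such that
\[
  \tau_\mu(k[z])=\frac1{2\pi i}\int_X\int_0^1\mathrm{Tr}(z^*\partial_sz)\,ds\,d\mu=\langle\mu,[\det z]\rangle
\]
for every $\mu\in M(X,S)$ and every unitary matrix $z$ over $C(Y)$ which is smooth in $s$.
\end{theorem}

Our $k$ is the negative of the map in \cite{E}. For the one-point system the formula gives $k[\theta]=[1]$, and by naturality this holds for all systems.

\begin{lemma}\label{lowdim}
Let $Y$ be a connected compact metric space and let $SK^1(Y)$ be the kernel of $\det\colon K^1(Y)\to H^1(Y)$. Then $\Z$ is a direct summand of $K^0(Y)$, the group $H^1(Y)$ is torsion free, and $K^1(Y)=H^1(Y)\oplus SK^1(Y)$. If $\dim Y\leq3$ then
\[
  K^0(Y)\cong\Z\oplus H^2(Y)\qquad\text{and}\qquad SK^1(Y)\cong H^3(Y).
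\]
\end{lemma}
\begin{proof}
The rank splits off $\Z$, and the inclusion $U(1)\subset U$ splits $\det$. If $z^n=e^{ig}$ with $n\geq1$ then $ze^{-ig/n}$ is constant, so $H^1(Y)$ is torsion free. The canonical H-maps $BU\to K(\Z,2)$ and $SU\to K(\Z,3)$ are isomorphisms on $\pi_i$ for $i\leq3$ and are onto on $\pi_4$. This gives the last assertion, naturally, for connected finite complexes of dimension at most $3$. The general case follows by passing to inverse limits.
\end{proof}

\begin{theorem}\label{necessary}
Let $(X,S)$ be minimal. Then $A=C^*(\Z,X,S)$ satisfies {\rm(A)}, {\rm(B)} and {\rm(C)}. If $\dim X\leq1$ then $K_0(A)$ is torsion free. If $X$ is connected then $[1]$ is indivisible.
\end{theorem}
\begin{proof}
Invariant measures exist, which gives (A). The space $Y$ is connected since it has a dense orbit. Theorem~\ref{CE} and Lemma~\ref{lowdim} give (B), and they give (C) with $H=k(H^1(Y))$ and $G_0=k(SK^1(Y))$. If $\dim X\leq1$ then $\dim Y\leq2$, so $G_0=0$.

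Suppose that $[1]$ is divisible by $n\geq2$. Then so is $[\theta]$ in $H^1(Y)$, and hence $e^{2\pi i\theta}=z^n$ for some map $z\colon Y\to S^1$. On $X=\theta^{-1}(0)$ the function $z$ has finite range and satisfies $z\circ S=e^{2\pi i/n}z$. Thus $X$ is not connected.
\end{proof}

\section{Nilpotent groups}

Our flows will be inverse limits of complexes whose edges may be travelled in one direction only. Loops must therefore be represented by positive words, and homotopies must pass through positive words. In this section we show that this can be arranged when the fundamental group is nilpotent, and that nilpotent fundamental groups suffice to produce the cohomology we need.

A {\em word} over a finite alphabet $\cA$ is a nonempty finite sequence of letters, without inverses. We write $\#U$ for the number of letters of $U$. A {\em relation} is a pair of words $r=(r^0,r^1)$. Let $\cR$ be a finite indexed family of relations; repetitions are allowed. A {\em derivation} is a finite sequence of steps, each of which replaces an occurrence of some $r^0$ in a word by $r^1$, or conversely. Its {\em chain} in $\Z^{\cR}$ is obtained by counting $+r$ for a step of the first kind and $-r$ for one of the second. A {\em filling} of an element $x$ of the free group $F(\cA)$ is an expression
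\[
   x=\prod_i x_i\bigl(r_i^0(r_i^1)^{-1}\bigr)^{\epsilon_i}x_i^{-1},\qquad x_i\in F(\cA),\quad r_i\in\cR,\quad\epsilon_i=\pm1,
\]
and its chain is $\sum\epsilon_ir_i$. A derivation from $UW$ to $VW$ gives a filling of $UV^{-1}$ with the same chain.

Let $Y'(\cR)$ be the presentation complex, with one vertex, an edge for each letter, and a 2-cell with boundary $r^0(r^1)^{-1}$ for each $r$. The group $\pi_2$ of a 2-complex relative to its 1-skeleton is generated by the translates of the 2-cells. So the chains of the fillings of $x$ are exactly the cellular chains of the singular discs bounded by $x$.

Now let $\Gamma$ be a finitely generated nilpotent group. Fix a central series with cyclic quotients, and elements $c_1,\dots,c_m$ generating the successive quotients from the top down. Thus $c_m$ is central. For $j\in\{-1,0,1\}^m$ put $c^j=c_1^{j_1}\cdots c_m^{j_m}$.

\begin{definition}
Let $(g_v)_{v\in\cV}$ be a nonempty finite family in $\Gamma$. The associated {\em decorated alphabet} is $\cA=\cV\times\{-1,0,1\}^m$, with the {\em value} homomorphism $\pi\colon F(\cA)\to\Gamma$ given by $\pi(v,j)=c^jg_v$. The letters $v=(v,0)$ are called {\em plain}. A right infinite word is {\em admissible} if plain letters occur in it infinitely often.

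A finite family $\cR$ is {\em ample} if $\pi(r^0)=\pi(r^1)$ for all $r\in\cR$ and if, whenever $U,V$ are words of equal value and $\omega$ is admissible, there is a derivation from $UW$ to $VW$ for some prefix $W$ of $\omega$.
\end{definition}

An ample family stays ample when finitely many pairs of words of equal value are added. For $L\geq 1$ its {\em padding}
\[
   \cR^L=\{(r^0W,r^1W)\colon r\in\cR,\ \#W=L\}
\]
is ample as well, as one sees by taking $L$ more letters of $\omega$.

\begin{lemma}\label{words}
Let $\cA$ be a decorated alphabet for $\Gamma$.
\begin{enumerate}
\item If $g\in\Gamma$ and $\omega$ is admissible, then $g\pi(W)$ is the value of a word for every sufficiently long prefix $W$ of $\omega$.
\item There is an ample family of relations.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $m$. For $m=0$ the group is trivial, and the relations $(a,b)$ and $(ab,a)$, for $a,b\in\cA$, form an ample family.

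Let $m\geq1$ and $c=c_m$. The letters with $j_m=0$ form a decorated alphabet $\overline\cA$ for $\Gamma/\langle c\rangle$. For a word $U$, let $\delta(U)$ be the sum of the coordinates $j_m$ of its letters, and let $\overline U$ be the result of setting these coordinates to zero. Then $\pi(U)=c^{\delta(U)}\pi(\overline U)$.

(1) By induction, $g\pi(W_1)=c^k\pi(P)$ for some prefix $W_1$, word $P$ and integer $k$. Let $W_1W_2$ be any prefix such that $W_2$ has at least $|k|$ plain letters. Changing $j_m$ to the sign of $k$ in $|k|$ of them gives a word $W_2'$ with $g\pi(W_1W_2)=\pi(PW_2')$.

(2) Take an ample family over $\overline\cA$. For each of its relations $(x,y)$, read in either direction, choose $k$ with $\pi(x)=c^k\pi(y)$, and call $(x,y,k)$ a move. If $c$ has finite order $o$, the triples $(a,a,\pm o)$ with $a\in\overline\cA$ are also moves. Let $\kappa\geq1$ bound $|k|$, $\#x$ and $\#y$ for all moves. Let $\cR$ consist of all pairs of words over $\cA$ of equal value with at most $2\kappa$ letters each.

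Relations between words of two letters allow us to permute the coordinates $j_m$ in a word and to cancel $+1$ against $-1$. So all words $U$ with given $\overline U=Z$ and $\delta(U)=d$ are joined by derivations. Write $[Z,d]$ for any of them. We claim that, for every move $(x,y,k)$, there is a derivation
\begin{equation}\label{move}
  \text{from }\ [Z_1xZ_2,\,d]\ \text{ to }\ [Z_1yZ_2,\,d+k]\qquad\text{if }\ |d|+\kappa\leq\#Z_2,
\end{equation}
where $Z_1$ may be empty. Indeed, place the nonzero coordinates $j_m$ on the last $|d|$ letters, and let $J$ consist of the first $\kappa$ letters of $Z_2$. Then apply the relation $(xJ,yJ')$, where $J'=[J,k]$.

Suppose now that $\pi(U)=\pi(V)$ and that $\omega$ is admissible. By induction there are a prefix $W_1$ and moves, with integers $k_1,\dots,k_s$, leading from $\overline{UW_1}$ to $\overline{VW_1}$. We have $c^{\delta(U)+\sum k_i}=c^{\delta(V)}$. After appending moves $(a,a,\pm o)$ if necessary, we may assume that $\delta(U)+\sum k_i=\delta(V)$. Choose a prefix $W=W_1W_2$ such that $W_2$ has at least $|\delta(UW_1)|+s\kappa$ plain letters. Then
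\[
  |\delta(UW)+k_1+\dots+k_{i-1}|+\kappa\leq|\delta(UW_1)|+s\kappa+|\delta(W_2)|\leq\#W_2
\]
for $1\leq i\leq s$. Hence (\ref{move}) applies to each move in turn and leads from $UW$ to $VW$.
\end{proof}

We also need to control the chains of derivations. The proof of the next result borrows the telescope argument from the group completion theorem \cite{MS}.

\begin{proposition}\label{chains}
Let $\cR$ be ample. Then $\pi$ identifies $\pi_1(Y'(\cR))$ with $\Gamma$. If $U,V$ are words, $d$ is the chain of a filling of $UV^{-1}$ and $\omega$ is admissible, then for every sufficiently long prefix $W$ of $\omega$ there is a derivation from $UW$ to $VW$ with chain $d$.
\end{proposition}
\begin{proof}
Fix a plain letter $v$. The map $\pi$ is onto since its image contains every $c_i$. Words of equal value are equal in $\pi_1(Y'(\cR))$, by ampleness. Given a letter $a$ and a word $U$, Lemma~\ref{words}(1) provides a word $U'$ and $N\geq0$ with $\pi(aU')=\pi(Uv^N)$. So the set of elements $Uv^{-N}$ of $\pi_1(Y'(\cR))$ is stable under left multiplication by every $a^{\pm1}$, and is the whole group. Such an element is trivial if its value is. This proves the first assertion.

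Let $\Sigma\subset\Z^{\cR}$ be the set of chains of closed derivations. It is a subgroup, because closed derivations at $P$ and at $P'$ can both be performed on $PP'$. Put $Q=\Z^{\cR}/\Sigma$. Consider triples $(U,N,q)$, with $U$ a word, $N\geq0$ and $q\in Q$. Identify $(U,N,q)$ with $(U',N',q')$ if, for some $M\geq N,N'$, there is a derivation from $Uv^{M-N}$ to $U'v^{M-N'}$ whose chain represents $q'-q$. Let $\cT$ be the set of equivalence classes.

The map $\cT\to\Gamma$ sending $(U,N,q)$ to $\pi(U)\pi(v)^{-N}$ is onto by Lemma~\ref{words}(1). The group $Q$ acts on each fiber by translation. The action is free by the definition of $\Sigma$ and transitive by ampleness. Prefixing a letter $a$ commutes with $Q$ and covers left multiplication by $\pi(a)$, so it is a bijection of $\cT$. Thus $F(\cA)$ acts on $\cT$. Since $(r^0U,N,q)$ is identified with $(r^1U,N,q+r)$, the element $r^0(r^1)^{-1}$ acts as translation by $r$. An element having a filling with chain $d$ therefore acts as translation by $d$. It follows that the chains of any two fillings of one element agree modulo $\Sigma$.

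Now let $U,V,d,\omega$ be as in the statement. Take a derivation from $UW$ to $VW$, with chain $d'$. Then $d-d'$ is the chain of a closed derivation at some word $P$. By Lemma~\ref{words}(1) with $g=\pi(P)^{-1}\pi(U)$, and by ampleness, we may lengthen $W$ so that a derivation joins $UW$ to a word beginning with $P$. Follow it, perform the closed derivation, return the same way, and then proceed to $VW$. The total chain is $d$.
\end{proof}

We turn to cohomology. The following lemma is standard.

\begin{lemma}\label{moore}
For every countable abelian group $G$ there are finite complexes $E_n$ of dimension at most $2$ with one vertex, and cellular maps $\psi_n\colon E_{n+1}\to E_n$, such that $H^1(E_n)=0$ and $\varinjlim H^2(E_n)\cong G$.
\end{lemma}
\begin{proof}
Choose a sequence generating $G$, and let $L_n$ be the kernel of the map $\Z^n\to G$ given by its first $n$ terms. As $L_{n+1}/L_n$ embeds in $\Z$, there are vectors $b_j=(b_{ji})_i$ such that $b_1,\dots,b_{l(n)}$ is a basis of $L_n$ for each $n$. Let $E_n$ have edges $y_1,\dots,y_{l(n)}$ and $n$ two-cells, the $i$th being attached along $\prod_{j\leq l(n)}y_j^{b_{ji}}$. Its cellular cochain complex in degrees $1,2$ is the inclusion $L_n\to\Z^n$. Let $\psi_n$ collapse the last 2-cell and the new edge, if there is one.
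\end{proof}

\begin{proposition}\label{tower}
Let $H_1\subset H_2\subset\cdots$ be finitely generated free abelian groups and let $G$ be a countable abelian group. There are finite complexes $D_n$ of dimension at most $2$ with one vertex, and cellular maps $\alpha_n\colon D_{n+1}\to D_n$, with the following properties.
\begin{enumerate}
\item $H^1(D_n)=H_n$, the maps $\alpha_n$ induce the inclusions, and $\varinjlim H^2(D_n)\cong G$.
\item $\Gamma_n=\pi_1(D_n)$ is nilpotent.
\item Let $\lambda\colon\Gamma_n\to\Hom(H_n,\Z)$ be the canonical surjection, let $\Gamma_n^\circ$ be its kernel, and let $\phi_n\colon\Gamma_{n+1}\to\Gamma_n$ be induced by $\alpha_n$. Then $\phi_n(\Gamma_{n+1}^\circ)$ has finite index in $\Gamma_n^\circ$.
\end{enumerate}
\end{proposition}
\begin{proof}
The inclusions $H_n\subset H_{n+1}$ are induced by maps between wedges of circles. Taking the wedge of these with the complexes of Lemma~\ref{moore}, we get complexes $D_n'$ satisfying (1). Let $F_n$ be the fundamental group of the 1-skeleton of $D_n'$. We write $F^{[1]}=F$, $F^{[k+1]}=[F,F^{[k]}]$ for the lower central series of a group $F$.

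Form $D_n$ by attaching 2-cells to $D_n'$ along finitely many normal generators of $F_n^{[n+1]}$. Then (2) holds, and the new cells have zero cellular boundary. The image of $F_{n+1}^{[n+2]}$ lies in $[F_n,F_n^{[n+1]}]$, and each element of this group bounds a disc in $D_n$ with chain zero. So the map $D_{n+1}'\to D_n'$ extends to a map $\alpha_n$ whose chain map kills the new cells. These cells therefore change neither $H^1$ nor the limit of the groups $H^2$, and (1) holds.

Put $J=\phi_n(\Gamma_{n+1})$. Since $H_n\subset H_{n+1}$, the image of $J$ in $\Gamma_n/\Gamma_n^{[2]}$ has finite index. Iterated commutators give surjections $(\Gamma_n/\Gamma_n^{[2]})^{\otimes k}\to\Gamma_n^{[k]}/\Gamma_n^{[k+1]}$, so the image of $J^{[k]}$ in the latter group has finite index for every $k$. Hence $J^{[2]}$ has finite index in $\Gamma_n^{[2]}$, which has finite index in $\Gamma_n^\circ$. As $J^{[2]}\subset\phi_n(\Gamma_{n+1}^\circ)\subset\Gamma_n^\circ$, this proves (3).
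\end{proof}

\section{Minimal flows}

In this section we build a minimal suspension flow with prescribed cohomology. The complexes we use are close to the directed 2-complexes of Guba and Sapir \cite{GS}. The way a flow arises on their inverse limit is familiar from properly ordered Bratteli diagrams \cite{HPS} and from substitution tilings which force their border \cite{AP}.

Suppose that each letter $a\in\cA$ has a positive integer {\em length} $|a|$. Extend the length additively to words, and suppose that $|r^0|=|r^1|$ for all $r\in\cR$. Parametrize the edge $a$ of $Y'=Y'(\cR)$ by a loop $\gamma_a$ defined on $[0,|a|]$, and let $\gamma_U$ denote the concatenation of these loops along a word $U$. Parametrize the 2-cell $r$ by $[0,1]\times[0,|r^0|]$, as a homotopy of based loops $\gamma_{(r,s)}$ from $\gamma_{r^0}$ to $\gamma_{r^1}$.

Suppose also that we are given a letter $a_0$ and a finite complex $E$ with a single vertex $e_0$. Attach $E\times[0,|a_0|]$ to $Y'$ by sending $(e_0,t)$ to $\gamma_{a_0}(t)$ and $E\times\{0,|a_0|\}$ to the vertex. This gives a loop $\gamma_e$ for each $e\in E$. We call the resulting space $Y$ a {\em directed complex}. It retracts onto $Y'$, and $Y/Y'$ is the reduced suspension $\Sigma E$.

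The {\em tiles} of $Y$ are the letters, the pairs $(r,s)$ with $0<s<1$, and the points $e\neq e_0$ of $E$. We read $(r,0)$, $(r,1)$ and $e_0$ as the words $r^0$, $r^1$ and $a_0$. The length $|\ell|$ of a tile is that of the domain of $\gamma_\ell$. Every point other than the vertex is $\gamma_\ell(t)$ for exactly one tile $\ell$ and one $t\in(0,|\ell|)$. The formula $\theta(\gamma_\ell(t))=t$ defines a continuous map $\theta\colon Y\to\R/\Z$. A {\em string} is a finite sequence of tiles. A {\em directed path} is a map $\R\to Y$ obtained by concatenating a two-sided sequence of tiles and translating the parameter.

\begin{definition}
A continuous map $f$ between directed complexes is a {\em proper substitution} if for each tile $\ell$ there is a string $\sigma(\ell)$ of length $|\ell|$ with $f\circ\gamma_\ell=\gamma_{\sigma(\ell)}$, and if the strings $\sigma(\ell)$ have a common first tile and a common last tile.
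\end{definition}

\begin{lemma}\label{flow}
Let $f_n\colon Y_{n+1}\to Y_n$ be proper substitutions and let $X_n=\theta^{-1}(0)\subset Y_n$. Then $Y=\varprojlim Y_n$ carries a flow $T$ whose orbits project to directed paths in every $Y_n$. It is the suspension flow of the restriction $S$ of $T^1$ to $X=\varprojlim X_n$.
\end{lemma}
\begin{proof}
Let $b$ and $b'$ be the common first and last tiles for $f_n$. For $|t|\leq1$ put
\[
   F_n(\gamma_\ell(s),t)=\gamma_{b'\sigma(\ell)b}(|b'|+s+t).
\]
At the vertex this does not depend on how the point is written as $\gamma_\ell(s)$. Moreover $F_n(\gamma(0),t)=f_n(\gamma(t))$ for every directed path $\gamma$. The defining formula is continuous on each of the finitely many compact pieces from which $Y_{n+1}\times[-1,1]$ is glued, and the last identity shows that it respects the gluing. So $F_n$ is continuous.

For $y=(y_n)\in Y$ and $|t|\leq1$ put $(T^ty)_n=F_n(y_{n+1},t)$. Let $\gamma$ be a directed path in $Y_{n+2}$ with $\gamma(0)=y_{n+2}$. Then $f_{n+1}\gamma$ is directed and $(T^ty)_{n+1}=f_{n+1}\gamma(t)$. It follows that $T^ty\in Y$, and that
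\[
  (T^sT^ty)_n=f_nf_{n+1}\gamma(s+t)=(T^{s+t}y)_n\qquad\text{when }|s|,|t|,|s+t|\leq1 .
\]
Thus $T$ extends to a flow. The projection of an orbit agrees locally with directed paths, so it is one. The maps $\theta$ commute with the $f_n$ and define a map on $Y$ with $\theta(T^ty)=\theta(y)+t$. This gives the last assertion.
\end{proof}

We now fix the data for this section and the next. They are a minimal Cantor system $(B,\beta)$, countable abelian groups $G_0$ and $G_1$, and a subgroup $H$ of
\[
   K^0(B,\beta)=C(B,\Z)/\{\chi-\chi\circ\beta\colon\chi\in C(B,\Z)\}
\]
which contains $u=[1]$. The group $H$ is countable and torsion free. Enumerate it as $\eta_1=u,\eta_2,\dots$, choose representatives $\chi_1=1,\chi_2,\dots$ in $C(B,\Z)$, and let $H_n$ be generated by $\eta_1,\dots,\eta_n$. Apply Proposition~\ref{tower} to $(H_n)$ and $G_1$, and fix elements $c_1,\dots,c_{m_n}$ in each $\Gamma_n$ as in Section~2. For $g\in\Gamma_n$ put $|g|=\lambda(g)(u)$. This is a homomorphism to $\Z$, and $|\phi_n(g)|=|g|$. Apply Lemma~\ref{moore} to $G_0$ to get $(E_n,\psi_n)$, taking $E_n$ to be a point if $G_0=0$.

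By \cite{HPS} there is a sequence of clopen Kakutani--Rokhlin partitions
\[
   \cQ=\{\beta^i(B_v)\colon v\in\cV,\ 0\leq i<h_v\}
\]
which refine one another, generate the topology, and have bases $\bigcup_vB_v$ decreasing to a point. The heights $h_v$ tend to infinity. If $\cQ'$ comes after $\cQ$, a tower $w$ of $\cQ'$ runs through the towers of $\cQ$ in an order which we record as a word $\omega_w$ over $\cV$. When $\cQ'$ is late enough these words all end with the same letter, since the tops of its towers lie in a single atom of $\cQ$.

If $\chi$ is constant on atoms, let $\chi(v)$ be the sum of its values on the levels of the tower $v$. Call $\cQ$ {\em $n$-fine} if $\chi_1,\dots,\chi_n$ are constant on its atoms and, for each $v\in\cV$, there is $\lambda_v\in\Hom(H_n,\Z)$ with $\lambda_v(\eta_i)=\chi_i(v)$ for $i\leq n$. A given coboundary sums to zero on the towers of all late partitions, and the relations among $\eta_1,\dots,\eta_n$ are finitely generated. So all late partitions are $n$-fine. If $\cQ$ is $n$-fine and $w$ is a tower of a later $(n+1)$-fine partition, then
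\begin{equation}\label{sum}
  \lambda_w|_{H_n}=\lambda_{v_1}+\dots+\lambda_{v_k},\qquad\text{where }\omega_w=v_1\cdots v_k .
\end{equation}

\begin{definition}
A {\em stage $n$} consists of the following.
\begin{enumerate}
\item[(a)] An $n$-fine partition $\cQ_n$, with set of towers $\cV_n$.
\item[(b)] A decorated alphabet $\cA_n=\cV_n\times\{-1,0,1\}^{m_n}$ for $\Gamma_n$, such that $\lambda(g_v)=\lambda_v$ for $v\in\cV_n$ and all the lengths $|a|:=|\pi(a)|$ are positive. In particular $|v|=h_v$.
\item[(c)] An ample family $\cR_n$ and a letter $a_n$. With $E_n$ they determine a directed complex $Y_n\supset Y_n'$. We require $X_n$ to be connected if $u$ is indivisible in $H$.
\item[(d)] Based maps $\iota_n\colon D_n\to Y_n'$ and $\rho_n\colon Y_n'\to D_n$ which induce the identity of $\Gamma_n$, and such that $\rho_n\iota_n$ induces the identity on cohomology.
\end{enumerate}
\end{definition}

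The cells $r$ and $(r^0W,r^1W)$ have the same boundary in the free group. So there are cellular maps $Y'(\cR^L)\to Y'(\cR)$ and $Y'(\cR)\to Y'(\cR^L)$, equal to the identity on the 1-skeleton, whose chain maps respectively forget the padding and add one fixed padding. We call them the {\em fold} and the {\em section}.

\begin{lemma}\label{stage}
Given {\rm(a)}, {\rm(b)} and any letter $a_n$, there are $\cR$, $\iota$ and $\rho$ satisfying {\rm(c)} and {\rm(d)}. These conditions also hold for every padding $\cR^L$, once $\iota$ is composed with the section and $\rho$ with the fold.
\end{lemma}
\begin{proof}
Start with any ample family. Suppose that $u$ is indivisible. Then some $g\in\Gamma_n$ has $|g|=1$, so by Lemma~\ref{words}(1) there are words $P,P'$ with $|P'|=|P|+1$. Let $Z$ be a word containing every letter. By the same lemma there are words $Q,Q'$ with $\pi(PZQ)=\pi(P'ZQ')$. Add the relation $r=(PZQ,P'ZQ')$. For $1\leq i\leq|Z|$, the path $s\mapsto\gamma_{(r,s)}(|P|+i)$ lies in $X_n$ and joins $\gamma_Z(i)$ to $\gamma_Z(i-1)$. So all points of $X_n$ in the 1-skeleton lie in one component. Any other point of $X_n$ is joined to one of them by varying the parameter $s$ or $e$ of its tile. Thus $X_n$ is connected. The same argument applies after adding relations or padding.

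The complexes $D_n$ and $Y'(\cR)$ have dimension at most $2$ and fundamental group $\Gamma_n$. Hence there are based maps $\iota,\rho$ between them inducing the identity of $\Gamma_n$. After a homotopy, $\rho\iota$ is the identity on the 1-skeleton, and then it differs from the identity on each 2-cell $e$ by some $\zeta_e\in\pi_2(D_n)$. Add a copy of the relation $(a_n,a_n)$ for each $e$. Up to homotopy this wedges a sphere $S^2_e$ onto $Y'(\cR)$. Extend $\rho$ over $S^2_e$ by $-\zeta_e$, and alter $\iota$ on $e$ by the class of $S^2_e$. Now $\rho\iota$ is homotopic to the identity. Finally, the section followed by the fold is the identity on cellular chains, so (d) passes to paddings.
\end{proof}

The next proposition is the inductive step. A metric is fixed on each $Y_k$ as soon as it has been constructed.

\begin{proposition}\label{step}
Suppose that stages $1,\dots,n$ and maps $f_1,\dots,f_{n-1}$ are given. There are a stage $n+1$, with $\cQ_{n+1}$ later than $\cQ_n$, and a proper substitution $f_n\colon Y_{n+1}\to Y_n$ with the following properties.
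\begin{enumerate}
\item For every tile $\ell$ of $Y_{n+1}$ and every $k\leq n$, the image of $\gamma_{\sigma(\ell)}$ in $Y_k$ is $\frac1n$-dense in the image of $Y_n$.
\item Every tile $\ell$ of $Y_{n+1}$ has $|\ell|\geq2^n$, and the tiles of $\sigma(\ell)$ which are not plain letters have total length at most $2^{-n}|\ell|$.
\item For $w\in\cV_{n+1}$, the string $\sigma(w)$ is obtained from $\omega_w$ by replacing a nonempty prefix $\omega_w'$ with a string of the same length, and $|\omega_w'|+1\leq2^{-n}h_w$.
\item $f_n$ is homotopic to a map of pairs $(Y_{n+1},Y_{n+1}')\to(Y_n,Y_n')$ whose restriction to $Y_{n+1}'$ acts on cohomology as $\iota_n\alpha_n\rho_{n+1}$ does, and whose quotient $\Sigma E_{n+1}\to\Sigma E_n$ is homotopic to $\Sigma\psi_n$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\em The prefix.} Every point of $Y_n$ lies on a tile. So there is a string $p=a_na_n\ell_1\cdots\ell_q$ whose part $\ell_1\cdots\ell_q$ has the density required in (1). Move the parameter of each $\ell_i$ which is not a letter along a path to $s=0$ or to $e_0$. This gives a continuous family of strings $p_s$, $0\leq s\leq1$, of constant length, in which $p_1=p$ and $p_0$ is a word.

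{\em The letters.} By Proposition~\ref{tower}(3) there is a finite set $\Xi\subset\Gamma_n^\circ$ with $\Gamma_n^\circ=\Xi^{-1}\phi_n(\Gamma_{n+1}^\circ)$. By Lemma~\ref{words}(1) and K\"onig's lemma there is $N\geq1$ such that
\begin{equation}\label{positive}
   \pi(p_0)^{-1}\,\phi_n(c^j)\,\xi\,\pi(W)
\end{equation}
is the value of a word for all $j\in\{-1,0,1\}^{m_{n+1}}$, all $\xi\in\Xi$ and all words $W$ of $N$ plain letters. None of these choices involves $\cQ_{n+1}$.

Let $\cQ_{n+1}$ be a late $(n+1)$-fine partition. For $w\in\cV_{n+1}$ write $\omega_w=\omega_w'\omega_w''$ with $\#\omega_w'=N$. Pick $g\in\Gamma_{n+1}$ with $\lambda(g)=\lambda_w$. By (\ref{sum}), $\pi(\omega_w)\phi_n(g)^{-1}$ lies in $\Gamma_n^\circ$. Multiplying $g$ on the left by a suitable element of $\Gamma_{n+1}^\circ$, we obtain $g_w\in\Gamma_{n+1}$ and $\xi_w\in\Xi$ with
\[
   \lambda(g_w)=\lambda_w\qquad\text{and}\qquad\phi_n(g_w)=\xi_w\,\pi(\omega_w).
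\]
The elements $g_w$ define $\cA_{n+1}$. For a letter $b=(w,j)$, let $P_b$ be a word whose value is (\ref{positive}) with $\xi=\xi_w$ and $W=\omega_w'$. Put
\[
   \sigma(b)=p\,P_b\,\omega_w''\qquad\text{and}\qquad\sigma_0(b)=p_0\,P_b\,\omega_w'',
\]
and extend $\sigma$ and $\sigma_0$ to words by concatenation. Then
\begin{equation}\label{value}
   \pi(\sigma_0(b))=\phi_n(\pi(b)).
\end{equation}
In particular $|b|=|\sigma(b)|>0$. The length $|pP_b|=|c^j|+|\omega_w'|$ is bounded independently of $\cQ_{n+1}$. We may therefore take $\cQ_{n+1}$ so late that $|pP_b|+1\leq2^{-n-1}|\omega_w''|$ for all $b=(w,j)$, and that all $\omega_w''$ end with the same letter. Then (3) holds, and (2) holds for letters with $2^{-n-1}$ in place of $2^{-n}$.

{\em The relations.} Choose a letter $a_{n+1}$, and take $\cR,\iota,\rho$ for $\cA_{n+1}$ from Lemma~\ref{stage}. The map $\iota_n\alpha_n\rho\colon Y'(\cR)\to Y_n'$ induces $\phi_n$. By (\ref{value}) it is homotopic to a cellular map $f'$ with $f'\circ\gamma_b=\gamma_{\sigma_0(b)}$ for every letter $b$. For $r\in\cR$ write $\sigma_0(r^i)=p_0U_r^i$, $i=0,1$. The cellular chain $f'_\#(r)$ is the chain of a filling of $\sigma_0(r^0)\sigma_0(r^1)^{-1}$, and so of a filling of its conjugate $U_r^0(U_r^1)^{-1}$.

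The image under $\sigma_0$ of any infinite word is admissible. By Proposition~\ref{chains} and K\"onig's lemma there is $L_1$ such that, for every $r\in\cR$ and every word $W_1$ over $\cA_{n+1}$ with $\#W_1=L_1$, there is a derivation
\begin{equation}\label{der}
   \text{from }\ U_r^0\,\sigma_0(W_1)\ \text{ to }\ U_r^1\,\sigma_0(W_1)\quad\text{with chain }f'_\#(r).
\end{equation}
Choose $L_2\geq2^{n+1}|r^0W_1|$ for all such $r$ and $W_1$. Put $\cR_{n+1}=\cR^{L_1+L_2}$, with $\iota_{n+1}$ and $\rho_{n+1}$ as in Lemma~\ref{stage}. This completes stage $n+1$.

Consider the cell $(r^0W_1W_2,r^1W_1W_2)$, where $\#W_i=L_i$. We define $f_n$ on it by the following path of strings. Start at $\sigma(r^0W_1)\sigma(W_2)$. Move each copy of $p$ in $\sigma(r^0W_1)$, except the first, along $p_s$ to $p_0$. We arrive at $p\,U_r^0\sigma_0(W_1)\,\sigma(W_2)$. Perform the derivation (\ref{der}), each step being realized by crossing the corresponding 2-cell of $Y_n'$. Then move the copies of $p_0$ back to $p$, ending at $\sigma(r^1W_1)\sigma(W_2)$. Every string on this path begins with $p$ and ends with $\sigma(W_2)$. By the choice of $L_2$, it satisfies (2).

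{\em The remaining tiles.} For $e\in E_{n+1}$, let $\sigma(e)$ be $\sigma(a_{n+1})$ with its second tile $a_n$ replaced by $\psi_n(e)$. Now $f_n$ is a proper substitution satisfying (1), (2) and (3).

For (4), repeat the definition of $f_n$ with $p_s$ in place of $p$, keeping the same derivations and moving the copies of $p_s$ only from $p_s$ to $p_0$ and back. As $s$ decreases from $1$ to $0$ we get a homotopy from $f_n$ to a map which takes $Y_{n+1}'$ into $Y_n'$. By (\ref{der}), its restriction has the same cellular chain map as the fold followed by $f'$. On the quotients it is $\Sigma\psi_n$, up to a reparametrization of the suspension coordinate.
\end{proof}

To obtain stage $1$, take a $1$-fine partition with $h_v+|c^j|>0$ for all $v$ and $j$, choose any $g_v$ with $\lambda(g_v)=\lambda_v$, and apply Lemma~\ref{stage}. Proposition~\ref{step} and Lemma~\ref{flow} then produce a dynamical system $(X,S)$ with suspension flow $(Y,T)$.

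\begin{theorem}\label{topology}
The system $(X,S)$ is minimal and $\dim X\leq2$. If $G_0=0$ then $\dim X\leq1$, and if $u$ is indivisible in $H$ then $X$ is connected. Moreover
\[
  H^1(Y)\cong H,\qquad H^2(Y)\cong G_1,\qquad H^3(Y)\cong G_0,
\]
and the first isomorphism takes $[\theta]$ to $u$.
\end{theorem}
\begin{proof}
The projection of an orbit of $T$ to $Y_{n+1}$ runs through a whole tile. By Proposition~\ref{step}(1), the projection of the orbit to $Y_k$ is $\frac1n$-dense in that of $Y$ for all $n\geq k$. So all orbits of $T$, and hence all orbits of $S$, are dense. The lengths of the tiles tend to infinity, so no orbit is periodic and $X$ is infinite.

Each $X_n$ is a finite complex of dimension at most $2$, and at most $1$ if $E_n$ is a point. These bounds pass to the inverse limit, and so does connectedness.

The reduced cohomology of $\Sigma E_n$ is concentrated in degree $3$, and $Y_n'$ is a retract of $Y_n$. So $H^i(Y_n)=H^i(Y_n')$ for $i\leq2$, and $H^3(Y_n)=H^2(E_n)$. Proposition~\ref{step}(4) now gives $H^3(Y)\cong G_0$. In degrees $i=1,2$ it gives $f_n^*=\rho_{n+1}^*\alpha_n^*\iota_n^*$. Since $\iota_n^*\rho_n^*$ is the identity, the maps $\iota_n^*$ induce an isomorphism from $H^i(Y)=\varinjlim H^i(Y_n)$ onto $\varinjlim H^i(D_n)$. This limit is $H$ for $i=1$ and $G_1$ for $i=2$. Under the identification $H^1(Y_n)=H_n$, a class $\eta$ has winding number $\lambda(\pi(a))(\eta)$ on the edge $a$. The map $\theta$ has winding number $|a|=\lambda(\pi(a))(u)$ there, so its class is $u$.
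\end{proof}

\section{Entropy}

The topology of $X$ comes from the cells of dimension at least two, but these cells carry very little measure. In this section we show that, as far as invariant measures can tell, $(X,S)$ is the Cantor system we started from. Call a Borel set {\em full} if it has measure one for every invariant probability measure.

\begin{proposition}\label{measures}
There is a Borel conjugacy $\Psi$ from a full invariant subset of $(X,S)$ onto a full invariant subset of $(B,\beta)$. The map $\Psi_*\colon M(X,S)\to M(B,\beta)$ is an affine homeomorphism, and
\[
   \langle\mu,\eta_k\rangle=\int_B\chi_k\,d(\Psi_*\mu)\qquad\text{for all }\mu\in M(X,S)\text{ and }k\geq1 .
\]
\end{proposition}
\begin{proof}
Identify $\cQ_n$ with $\{(v,i)\colon v\in\cV_n,\ 0\leq i<h_v\}$. For $x\in X$ put $\pos_n(x)=(\ell,i)$, where $(T^{1/2}x)_n=\gamma_\ell(i+\frac12)$. Along an orbit of $S$, the position $\pos_n$ runs through $(\ell,0),\dots,(\ell,|\ell|-1)$ for one tile $\ell$ after another. By Proposition~\ref{step}(2), every orbit visits the set $\{\pos_n\notin\cQ_n\}$ with upper density at most $2^{-n}$. So this set has measure at most $2^{-n}$ for every $\mu\in M(X,S)$.

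Call an atom $(w,i)\in\cQ_{n+1}$ {\em good} if $|\omega_w'|\leq i<h_w-1$. By Proposition~\ref{step}(3), at most a fraction $2^{-n}$ of the levels of each tower are not good. Also, if $(w,i)$ is good and is contained in the atom $(v,i')$ of $\cQ_n$, then
\begin{equation}\label{good}
   f_n(\gamma_w(i+t))=\gamma_v(i'+t)\qquad\text{for }0\leq t\leq1 .
\end{equation}
For every $\mu$, the set where $\pos_{n+1}$ is not a good atom has measure at most $2^{1-n}$. Let $X_*$ be the set of $x$ such that $\pos_n(x)$ is a good atom for all large $n$. Let $B_*$ be the set of points of $B$ whose atom in $\cQ_n$ is good for all large $n$. Both sets are full by the Borel--Cantelli lemma.

For $x\in X_*$ the atoms $\pos_n(x)$ are eventually nested, by (\ref{good}). Let $\Psi(x)\in B_*$ be the point to which they shrink. The map $\Psi$ is Borel, and it is injective because $\pos_n(x)$ determines $x_n$. If a point of $B_*$ has atoms $(v_n,i_n)$, then by (\ref{good}) the points $\gamma_{v_n}(i_n+\frac12)$, for large $n$, are the coordinates of some $y\in Y$, and $T^{-1/2}y$ is a preimage. So $\Psi\colon X_*\to B_*$ is a Borel bijection, and hence a Borel isomorphism.

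Good atoms are neither at the top nor at the bottom of a tower. So for $x\in X_*$ and large $n$, the position $\pos_n(S^{\pm1}x)$ is the atom containing $\beta^{\pm1}\Psi(x)$. Thus $S^{\pm1}x\in X_*$ if and only if $\beta^{\pm1}\Psi(x)\in B_*$, and in that case $\Psi(S^{\pm1}x)=\beta^{\pm1}\Psi(x)$. Therefore $\Psi$ restricts to a conjugacy between the full sets $\bigcap_{k\in\Z}S^kX_*$ and $\bigcap_{k\in\Z}\beta^kB_*$, and $\Psi_*$ is an affine bijection.

Let $C\subset B$ be clopen, and let $n$ be so large that $C$ is a union of atoms of $\cQ_n$. The set $C_n$ of those $x$ for which $\pos_n(x)$ is one of these atoms is closed. If $\pos_k(x)$ is good for all $k>n$ then $\pos_n(x)$ is the atom containing $\Psi(x)$. Hence $|\mu(C_n)-\Psi_*\mu(C)|\leq2^{2-n}$ for all $\mu$. So $\mu\mapsto\Psi_*\mu(C)$ is a uniform limit of upper semicontinuous functions, and is upper semicontinuous. The same is true for $B\setminus C$, so this function is continuous. By compactness $\Psi_*$ is a homeomorphism.

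Finally, represent $\eta_k$ by a map $z\colon Y\to S^1$ which factors through $Y_k$. Let $n\geq k$ and $v\in\cV_n$. If $\pos_n(x)=(v,0)$, then $\sum_{0\leq i<h_v}\rot_z(S^ix)$ is the winding number of $\eta_k$ on the edge $v$, which is $\lambda_v(\eta_k)=\chi_k(v)$. Since $\{\pos_n=(v,i)\}=S^i\{\pos_n=(v,0)\}$, invariance of $\mu$ gives
\[
  \int_{\{\pos_n\in\cQ_n\}}\rot_z\,d\mu=\int_{\{\pos_n\in\cQ_n\}}\chi_k(\pos_n(x))\,d\mu(x),
\]
where the last integrand is the value of $\chi_k$ on the atom $\pos_n(x)$. The formula follows by bounded convergence as $n\to\infty$.
\end{proof}

We collect the outcome of the construction.

\begin{theorem}\label{model}
Let $(B,\beta)$ be a minimal Cantor system, let $H$ be a subgroup of $K^0(B,\beta)$ containing $u=[1]$, and let $G_0,G_1$ be countable abelian groups. There is a minimal system $(X,S)$, with crossed product $A$, which has the following properties.
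\begin{enumerate}
\item $\dim X\leq2$, and $\dim X\leq1$ if $G_0=0$. If $u$ is indivisible in $H$ then $X$ is connected.
\item There is a Borel conjugacy $\Psi$ between full invariant subsets of $X$ and $B$, and $\Psi_*$ is an affine homeomorphism. In particular $\topentr(S)=\topentr(\beta)$.
\item $K_1(A)\cong\Z\oplus G_1$ and $K_0(A)\cong H\oplus G_0$, in such a way that $[1]=(u,0)$ and
\[
   \tau_\mu([\chi],g)=\int_B\chi\,d(\Psi_*\mu)\qquad\text{for }[\chi]\in H,\ g\in G_0,\ \mu\in M(X,S).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is in Theorem~\ref{topology}. Part (2) follows from Proposition~\ref{measures} and the variational principle. Since $\dim Y\leq3$, part (3) follows from these two results together with Theorem~\ref{CE} and Lemma~\ref{lowdim}.
\end{proof}

\section{Applications}

We now combine Theorem~\ref{model} with two known results. The first is the classification theorem, which is the work of many people; see \cite{GLN,CGSTW} and the references there.

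\begin{theorem}\label{classification}
Two classifiable C*-algebras are isomorphic if there are an isomorphism of their $K_1$ groups, a unit preserving isomorphism of their $K_0$ groups, and an affine homeomorphism of their trace simplices, such that the last two respect the pairings between traces and $K_0$.
\end{theorem}

The second combines the realization theorem of \cite{HPS} with the results of Boyle and Handelman \cite{BH} and Sugisaki \cite{Su} on entropy within a strong orbit equivalence class.

\begin{theorem}\label{cantor}
Let $D$ be a countable noncyclic simple dimension group with an order unit, and let $h\in[0,\infty]$. There is a minimal Cantor system $(B,\beta)$ of entropy $h$ with $K^0(B,\beta)\cong D$ as ordered groups with unit. Integration identifies $M(B,\beta)$ with the state space of $D$.
\end{theorem}

The following is the main result of the paper.

\begin{theorem}\label{main}
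Let $A$ be a classifiable C*-algebra and let $h\in[0,\infty]$. The following are equivalent.
\begin{enumerate}
\item $A\cong C^*(\Z,X,S)$ for some dynamical system $(X,S)$.
\item $A$ has a trace, $\Z$ is a direct summand of $K_1(A)$, and $K_0(A)=H\oplus G_0$, where $H$ is torsion free and contains $[1]$, and every trace vanishes on $G_0$.
\item $A\cong C^*(\Z,X,S)$ for a minimal system with $\dim X\leq2$ and $\topentr(S)=h$.
\end{enumerate}
Suppose that these hold. In {\rm(3)} one can have $\dim X\leq1$ if and only if $K_0(A)$ is torsion free, and one can have $X$ connected if and only if $[1]$ is indivisible. When both conditions are met, one can have both at once.
\end{theorem}
\begin{proof}
Clearly (3) implies (1). In (1) the system is infinite and minimal because $A$ is simple. So Theorem~\ref{necessary} gives (2) and the two ``only if'' assertions.

Assume (2), and write $K_1(A)=\Z\oplus G_1$. If $K_0(A)$ is torsion free, take $H=K_0(A)$ and $G_0=0$. The traces of $A$ form a metrizable Choquet simplex $\Delta$. Each $\eta\in H$ defines a continuous affine function $\widehat\eta\in\Aff(\Delta)$. Choose a countable dense $\Q$-linear subspace $V$ of $\Aff(\Delta)$. Order $D=H\oplus V$ by declaring a nonzero element $(\eta,f)$ positive when $\widehat\eta+f$ is strictly positive. The group $D$ is torsion free, has dense image in $\Aff(\Delta)$, and $u=([1],0)$ is sent to the constant $1$. Hence $D$ is a noncyclic simple dimension group with order unit $u$, and evaluation identifies $\Delta$ with its state space \cite[Chapter~14]{Go}.

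Take $(B,\beta)$ from Theorem~\ref{cantor}, and apply Theorem~\ref{model} to $H\subset D$, $G_0$ and $G_1$. The resulting system $(X,S)$ has entropy $h$ and has the asserted dimension and connectedness. Its crossed product has the same $K$-groups, unit and trace simplex as $A$. The pairings agree on $H$ by construction, and both vanish on $G_0$. Since $X$ is finite dimensional, the crossed product is classifiable \cite{TW}. By Theorem~\ref{classification} it is isomorphic to $A$.
\end{proof}

We return to the setting of \cite{I}.

\begin{corollary}\label{curves}
The crossed products by minimal homeomorphisms of connected 1-dimensional compact metric spaces are exactly the classifiable C*-algebras with a trace, torsion free $K_0$, indivisible unit, and $\Z$ as a direct summand of $K_1$. Each of them is the crossed product by such a homeomorphism of entropy $h$, for every $h\in[0,\infty]$.
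\end{corollary}
\begin{proof}
These crossed products are classifiable by \cite{TW}, and an infinite connected compact metric space has dimension at least $1$. Now use Theorems~\ref{necessary} and~\ref{main}.
\end{proof}

Entropy is invariant under flip conjugacy. So every minimal homeomorphism of a connected 1-dimensional space shares its crossed product with continuum many others, no two of which are flip conjugate. This applies to every minimal time-$t$ map of the suspension of a Cantor system, whatever its invariant measures. We do not claim that the other homeomorphisms are again time-$t$ maps.

When the trace is unique, more than the entropy can be prescribed.

\begin{corollary}\label{JK}
Let $A$ be a classifiable C*-algebra satisfying {\rm(B)} and {\rm(C)}, with a unique trace and indivisible unit. Then every ergodic automorphism of a nonatomic Lebesgue probability space is measurably conjugate to a minimal uniquely ergodic system $(X,S)$ with $X$ connected and $C^*(\Z,X,S)\cong A$. One can take $\dim X\leq2$, and $\dim X=1$ if $K_0(A)$ is torsion free.
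\end{corollary}
\begin{proof}
In the proof of Theorem~\ref{main} the system $(B,\beta)$ is now uniquely ergodic. It has no nontrivial finite factor, since $u$ is indivisible in $D$. By the strong orbit realization theorem of Ormes \cite{O}, the strong orbit equivalence class of such a system contains a model of every ergodic automorphism of a nonatomic Lebesgue probability space. That model has the same dimension group with unit \cite{GPS}. Use it in place of $(B,\beta)$ and apply Theorem~\ref{model}(2).
\end{proof}

\begin{example}
Every irrational rotation algebra is the crossed product by a minimal uniquely ergodic homeomorphism of a connected 1-dimensional space which is measurably conjugate to a Bernoulli shift of any given positive entropy.
\end{example}

Indeed, such an algebra has a unique trace and $K_0\cong K_1\cong\Z^2$, with $[1]$ part of a basis, so Corollary~\ref{JK} applies.\hfill$\Box$

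\medskip
Condition (C) is a real restriction, even for finitely generated $K$-groups.

\begin{example}
There is a classifiable C*-algebra $A$, with a unique trace and $K_1(A)\cong\Z$, such that $M_2(A)$ is the crossed product of a dynamical system and $A$ is not.
\end{example}

By the range theorem for the Elliott invariant \cite{El,GLN}, there is a classifiable $A$ with a unique trace, $K_1(A)=\Z$, $K_0(A)=\Z\oplus\Z/2\Z$ and $[1]=(2,1)$. In a decomposition as in (C), the group $G_0$ would be the torsion subgroup. Then $H$ would be generated by $(1,0)$ or by $(1,1)$, and would not contain $(2,1)$. For $M_2(A)$ the unit is $(4,0)$, and $H=\Z\oplus0$ will do.\hfill$\Box$

\medskip
We end with a remark on systems of positive mean dimension. Their crossed products need not absorb $\cZ$ \cite{GK}, and we do not describe them up to isomorphism. However, Theorem~\ref{necessary} holds for all minimal systems, and tensoring with $\cZ$ changes none of the data in Theorem~\ref{classification}. So Theorem~\ref{main} has the following consequence.

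\begin{corollary}
For every minimal system $(X,S)$ and every $h\in[0,\infty]$ there is a minimal system $(X',S')$, with $\dim X'\leq2$ and $\topentr(S')=h$, such that
\[
   C^*(\Z,X,S)\otimes\cZ\cong C^*(\Z,X',S').
\]
If $X$ is connected then $X'$ can be taken connected.
\end{corollary}

When $(X,S)$ has mean dimension zero, the factor $\cZ$ can be omitted by \cite{EN}.

\end{document}
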